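\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\renewcommand{\O}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Bun}{\mathbf{Bun}}
\newcommand{\uP}{\mathbf{Pic}}
\newcommand{\MB}{\mathbf M_{\mathrm B}}
\newcommand{\MD}{\mathbf M_{\mathrm{Dol}}}
\DeclareMathOperator{\GL}{GL}
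\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Topological torsion in higher rank]{Topological torsion and the $p$-adic Simpson correspondence in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a connected proper rigid space over any complete algebraically closed extension $K$ of $\Q_p$. We show that a $v$-vector bundle on $X$ comes from a continuous representation of the \'etale fundamental group if and only if its Frobenius orbit is relatively sequentially compact in a natural moduli stack. For smooth projective $X$, one limit point of the orbit is enough. This extends Heuer's topological torsion criterion from line bundles to all ranks, and it describes the Betti moduli stack inside the stack of $v$-vector bundles.

\medskip

In contrast to rank one, the condition cannot in general be moved to the Higgs side independently of choices. In rank two, the essential image of the representations can depend on the lift of $X$, and the Betti moduli stack need not be the twist of any substack of Higgs bundles.
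\end{abstract}
\maketitle

\section{Introduction}

On a complex projective manifold, semistability and the vanishing of Chern classes single out the Higgs bundles that come from representations of the fundamental group \cite{Sim}. For a connected smooth proper rigid space $X$ over a complete algebraically closed field $K|\Q_p$, Heuer found the corresponding condition in rank one \cite[Theorem~1.1]{H1}: the underlying line bundle $L$ has to be \emph{topologically torsion}, that is, $L^{n!}\to 1$ in the Picard variety. Over general $K$, this is not a numerical condition.

Our main result extends this theorem to all ranks. Tensor powers do not preserve the rank, so we replace them by Frobenius twists. A $v$-vector bundle $V$ on $X$ is a point of a stack $\Bun_r$ that parametrises an untilt of $K^\flat$ together with a vector bundle on the diamond $X$ for the resulting structure sheaf. Frobenius acts on this stack, and it moves the untilt $K$ towards characteristic $p$. One can therefore ask whether the points $\varphi^nV$ converge, where convergence means extension to a family over $\N\cup\{\infty\}$ (Definition~\ref{d:tt}).

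\begin{Theorem}\label{t:main}
Let $X$ be a connected proper rigid space over any complete algebraically closed field $K|\Q_p$. For a $v$-vector bundle $V$ on $X$ of any rank $r$, the following are equivalent:
\begin{enumerate}[(a)]
\item $V$ comes from a continuous representation $\pi_1(X)\to\GL_r(K)$.
\item $V$ is \textnormal{topologically torsion}: every subsequence of $(\varphi^nV)_{n\in\N}$ has a convergent subsequence.
\end{enumerate}
If $X$ is smooth and projective, they are also equivalent to each of the following:
\begin{enumerate}[(a),start=3]
\item The sequence $(\varphi^{n!}V)_{n\in\N}$ converges.
\item Some subsequence of $(\varphi^nV)_{n\in\N}$ converges.
\end{enumerate}
\end{Theorem}

For smooth $X$, a $B_{\mathrm{dR}}^+/\xi^2$-lift $\mathbb X$ of $X$ and an exponential identify $v$-vector bundles with Higgs bundles \cite{H2}. So the theorem describes the essential image of the representations, as asked in \cite[Question~1.6]{H1}, in every rank and over every $K$. For projective $X$ it gives a dichotomy: the orbit of $V$ either approaches a finite cycle, given by the residual representation, or has no limit point at all.

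\subsection{The Betti moduli stack in higher rank}
In rank one, the character variety is the part of the $v$-Picard functor on which $n\mapsto L^n$ extends to $\wh\Z$ \cite[Theorem~1.8]{H1}. To generalise this, let $\wh\N=\N\sqcup\wh\Z$ be the closure of $\N$ in $(\N\cup\{\infty\})\times\wh\Z$. Let $\MB$ be the $v$-stack that sends a perfectoid space $T$ over $K$ to the continuous representations of $\pi_1(X)$ on vector bundles of rank $r$ on $T$.

\begin{Theorem}\label{t:family}
Let $X$ be connected, smooth and proper. Then $\MB$ is the full substack of those $v$-vector bundles $V$ on $X\times T$ for which, $v$-locally on $T$, the map
\[\N\times T\to\Bun_r,\quad n\mapsto\varphi^nV,\]
extends to $\wh\N\times T$.
\end{Theorem}

For $r=1$, there is moreover a space $\MD$ of Higgs line bundles, independent of all choices, of which $\MB$ is a twist by $p$-power torsion line bundles \cite[Theorem~1.3]{H1}. For curves, Heuer--Xu extended the twist to the stacks of \emph{all} $v$-vector bundles and Higgs bundles, using $p$-power torsion line bundles on spectral curves \cite[Theorems~1.1 and 1.2]{HX}. We show that this twist does not in general restrict to $\MB$.

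\begin{Theorem}\label{t:noDol}
Let $X$ be a connected smooth projective curve of genus at least $5$ on which some line bundle of degree $0$ is not topologically torsion. Fix any lift $\mathbb X$ and any exponential.
\begin{enumerate}
\item Some Higgs bundle of rank two corresponds to a representation, while its twist by a $p$-torsion line bundle on its spectral curve does not.
\item Some nilpotent Higgs bundle of rank two corresponds to a representation for $\mathbb X$, but not for a suitable other lift.
\end{enumerate}
\end{Theorem}

The assumption on line bundles holds, for example, if $X$ has good reduction and the residue field of $K$ is not algebraic over $\F_p$, see \cite[Remark~1.9]{H1}. By part 2, no condition on the Higgs bundle alone describes the essential image over general $K$. This is why Theorem~\ref{t:main} is stated for $v$-vector bundles.

\subsection{Known results}
The question of the essential image goes back to Faltings \cite[\S5]{Fal}. Over $\C_p$, Deninger--Werner \cite{DW} and W\"urthen \cite{Wur} attach representations to vector bundles with numerically flat reduction, and Xu \cite{Xu} characterises the image for curves over $\overline\Q_p$ in terms of models over finite covers. Abeloid varieties are treated in \cite{HMW}. Heuer--Xu prove that the representations form an open substack \cite{HX}, and Theorem~\ref{t:family} identifies this substack. Xu--Zhu \cite{XZ} show that on a curve of genus at least $2$ over $\C_p$, a semistable Higgs bundle of rank two and degree zero with non-zero nilpotent Higgs field comes from a representation for \emph{some} lift. We borrow from them the idea of combining small Higgs fields with a change of lift.

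The prototype of Theorem~\ref{t:main} is the theorem of Lange--Stuhler \cite{LS} that Frobenius-periodic bundles in characteristic $p$ are trivialised by finite \'etale covers. Frobenius is applied to a given lattice modulo $p$ in \cite{DW,Wur}. In Theorem~\ref{t:main}, no lattice is given. Varying the untilt is familiar from the Fargues--Fontaine curve and from $p$-adic twistor theory \cite{ALRS}.

\begin{Remark}
We do not know whether (d) implies (a) without the assumption that $X$ is smooth and projective, which enters only through Lemma~\ref{l:lines}. We also do not discuss whether, for $K=\C_p$, condition (b) can be replaced by a numerical one.
\end{Remark}

\subsection{The approach via ultrapowers}
The difficulty is that $\Bun_r$ is not separated. Convergence of $\varphi^{n_k}V$ to $W$ provides a sequence of local bases of $V$, but there is no bound on the matrices that relate them. To compare two such bases, we have to twist both by the same power of Frobenius, and this power is the wrong one for one of them.

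Our main technical result, Theorem~\ref{t:compact}, says that twisting by a smaller power still yields a limit, now over an ultrapower of $K^\flat$. It rests on Tate--Sen estimates that hold uniformly for all invariant norms, in the spirit of the bounds of Dwork--Robba \cite{DR}. All limits obtained at the same times have the same semisimplification. From this we get an approximate Frobenius structure on the graded pieces of a filtration, to which Lang's theorem applies.

\subsection*{Structure of the article}
In \S2 we define the Frobenius orbit and prove the easy implications of Theorem~\ref{t:main}. We study its possible limits in \S3 and their ultrapowers in \S4. The compactness theorem is proved in \S5, Theorems~\ref{t:main} and \ref{t:family} in \S6, and Theorem~\ref{t:noDol} in \S7.

\subsection*{Notation}
Throughout, $X$ is a connected proper rigid space over $K$, viewed as a diamond over $F:=K^\flat$. We fix $t\in F$ with $t^\sharp=p$ and normalise $|p|=|t|=e^{-1}$. We fix a base point in $X(K)$, and write $\pi_1(X)$ for the \'etale fundamental group and $\wt X\to X$ for the universal pro-finite-\'etale cover. A bundle is \emph{pro-finite-\'etale} if it is trivial on $\wt X$.

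Points are geometric points of rank one. For functions and matrices, $\|\cdot\|$ is the supremum norm. We write $Z'\Subset Z$ if $Z'$ lies in the Berkovich interior of $Z$ over $K$. We freely use resolution of singularities \cite{Tem}, and the following facts on affinoid perfectoid spaces: $\O^+$ is almost acyclic, and $v$-vector bundles are finite projective modules \cite[Theorem~3.5.8]{KL}.

\section{The Frobenius orbit}

\subsection{Topological torsion}
Let $T$ be a perfectoid space over $F$ with an untilt $T^\sharp$, where $p$ need not be invertible. Every perfectoid space over $X\times_FT$ inherits an untilt, which gives a $v$-sheaf of rings $\O^\sharp$. Let $\Bun_r(T)$ be the groupoid of pairs of an untilt and a locally free $\O^\sharp$-module of rank $r$ on $(X\times_FT)_v$.

The untilt $K$ of $F$ is defined by $p-[t]\in W(\O_F)$, and its bundles are the $v$-vector bundles on $X$. The untilt $F$ is defined by $p$, and we call its bundles \emph{$\O^\flat$-bundles}. Extension of scalars along the Witt vector Frobenius is an automorphism $\varphi$ of $\Bun_r$. If $V$ is a $v$-vector bundle, then $\varphi^nV$ belongs to the untilt defined by $p-[t]^{p^n}$, and these elements converge to $p$.

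\begin{Definition}\label{d:tt}
Let $n_1<n_2<\cdots$. We say that $\varphi^{n_k}V$ \textbf{converges} to an $\O^\flat$-bundle $W$ if some morphism $(\N\cup\{\infty\})\times\Spa(F)\to\Bun_r$ has fibre $\varphi^{n_k}V$ at $k$ and fibre $W$ at $\infty$. We then call $W$ a \textbf{limit point} of $V$. We call $V$ \textbf{topologically torsion} if every subsequence of $(\varphi^nV)$ has a convergent subsequence.
\end{Definition}

\subsection{Cocycles}
Fix a pro-\'etale cover $Y\to\wt X$ by a strictly totally disconnected space. Then $Y_1:=Y\times_XY$ is affinoid perfectoid. Every bundle has a basis on $Y$, and thus a cocycle $c$ on $Y_1$. Changing the basis by a matrix $B$ replaces $c$ by
\[c^B:=\pr_1^*B^{-1}\cdot c\cdot\pr_2^*B.\]

For a function or matrix $x$ on an affinoid perfectoid space over $K$, we choose an approximate tilt $x^\flat$ with $\|(x^\flat)^\sharp-x\|\le2|p|\,\|x\|$. In characteristic $p$, the map $\varphi$ raises entries to the $p$-th power. We will often use the following consequence of $\O^+/p=\O^{\flat+}/t$. If elements $x$ of norm $\le e^{C/p^n}$ satisfy a polynomial identity over $\Z$ of bounded degree, then the $\varphi^nx^\flat$ have norm $\le e^C$ and satisfy the same identity up to an error that tends to $0$ as $n\to\infty$.

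\begin{Lemma}\label{l:cocycle}
The sequence $\varphi^{n_k}V$ converges to $W$ if and only if $V$ has cocycles $c_k$ such that $\varphi^{n_k}c_k^\flat$ converges to a cocycle $g$ of $W$.
\end{Lemma}
\begin{proof}
A family is free on the totally disconnected space $(\N\cup\{\infty\})\times Y$, and its cocycle gives the $c_k$ and $g$. Conversely, the cocycle $\varphi^{n_k}c_k$ of $\varphi^{n_k}V$ lifts to a matrix of Witt vectors of the form $[\varphi^{n_k}c_k^\flat]+[t]^{M_k}z_k$, with $z_k$ integral and $M_k\to\infty$. These lifts converge to $[g]$, so they define a cocycle over $\N\cup\{\infty\}$.
\end{proof}

By the primitive comparison theorem \cite[Theorem~3.17]{S2} for the finite \'etale covers of $X$, we have almost isomorphisms $H^0(\wt X,\O^+/p)=\O_K/p$ and $H^1(\wt X,\O^+/p)=0$. In particular, $\O(\wt X)=K$ and $\O^\flat(\wt X)=F$. Hence the pro-finite-\'etale $v$-vector bundles and $\O^\flat$-bundles are those that come from continuous representations over $K$ and $F$, respectively. The next lemma is standard, cf.\ \cite[\S3]{Wur}.

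\begin{Lemma}\label{l:near1}
A $v$-vector bundle or $\O^\flat$-bundle is pro-finite-\'etale if it has a cocycle $c$ with $\|c-1\|<1$ on $Y\times_{\wt X}Y$. The same holds if $c$ has distance $<1$ on $Y_1$ from the Teichm\"uller lift of a locally constant cocycle with values in some $\GL_r(\F_q)$.
\end{Lemma}
\begin{proof}
The cocycle defines a lattice $V^+$ on $\wt X$ with a basis modulo some $\varpi$ with $|\varpi|=|p|^{1/p^j}$. Via Frobenius, $H^1(\wt X,V^+/\varpi)$ is almost zero. So the maps $H^0(\wt X,V^+/\varpi^{i+1})\to H^0(\wt X,V^+/\varpi^i)$ are almost surjective. Thus $\varpi^{1/2}$ times the basis lifts to $V^+$, and the lifts form a basis of $V$. In the second case, the locally constant cocycle defines a finite \'etale torsor, which is trivial on $\wt X$. A locally constant change of basis reduces us to the first case.
\end{proof}

\begin{Proposition}\label{p:easy}
If $V$ comes from a continuous representation $\rho$, then $n\mapsto\varphi^nV$ extends to $\wh\N$. In particular, (a) implies (b), (c) and (d) in Theorem~\ref{t:main}.
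\end{Proposition}
\begin{proof}
We may assume that $\rho$ takes values in $\GL_r(\O_K)$, and that its reduction $\bar\rho$ is block triangular with irreducible diagonal blocks. After conjugating by a block scalar matrix whose entries have absolute values close to $1$, the reduction is semisimple. As it has finite image, we may then assume that it takes values in some $\GL_r(\F_q)$. By compactness, $\|\rho-[\bar\rho]\|<1$.

Composing $\rho$ and $\bar\rho$ with $Y_1\to\pi_1(X)$ gives cocycles $c$ and $\bar c$ with $\varphi^nc^\flat-\varphi^n\bar c\to0$. The sequence $\varphi^n\bar c$ is periodic, so the proof of Lemma~\ref{l:cocycle} yields a family over $\wh\N$.
\end{proof}

\section{Vector bundles in characteristic $p$}

The aim of this section is to show that $\O^\flat$-bundles behave like local systems.

\subsection{A Montel lemma}
A \emph{chart} of a smooth rigid space is an affinoid open $U$ with a finite \'etale map to the torus $\TT=\Spa K\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. For $\rho<1$, let $U(\rho)\Subset U$ be the locus where all $|T_i-1|\le\rho$. Adjoining $p^n$-th roots of the $T_i$ gives covers $\TT_n$ and $U_n$. Their limits $\TT_\infty$ and $U_\infty$ are affinoid perfectoid torsors under $\Gamma\cong\Z_p^d$. The following is a variant of a result of Achinger \cite[\S6.6]{Ach}.

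\begin{Lemma}\label{l:charts}
Every interior point $x$ of a smooth rigid space lies in $U(\rho)$ for some chart $U$ and some $\rho<1$.
\end{Lemma}
\begin{proof}
Choose an affinoid with $x$ in its interior on which $\Omega^1$ has a basis $dy_1,\dots,dy_d$ with $\|y_i\|\le1$. Let $(z_1,\dots,z_d)$ be a finite map to the unit polydisc, and put $T_i=z_i^{p^k}+py_i+a_i$ with $a_i\in\O_K$. The map $(T_1,\dots,T_d)$ is finite because its reduction is. It is \'etale for $k\gg0$ because $dT_i/p$ is then close to $dy_i$. As $x$ is interior, it reduces to a closed point, so we can arrange that $|T_i(x)-1|<1$. Let $U$ be the preimage of $\TT$.
\end{proof}

We recall Scholze's finiteness lemma \cite[Lemma~5.6]{S1}. Let $U$ be an affinoid with a map to $\TT$ that is a composite of rational embeddings and finite \'etale maps, and let $U'\Subset U$ be rational. Then
\begin{equation}\label{eq:Scholze}
\text{the image of }H^0(U,\O^+/p)\to H^0(U',\O^+/p)\text{ is almost finitely generated over }\O_K.
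\end{equation}
Frobenius identifies $\O^+/p$ with $\O^{\flat+}/t^M$ for every power $M$ of $p$, so this applies to all these sheaves at once.

\begin{Lemma}\label{l:Montel}
Let $Z'\Subset Z$ be affinoid rigid spaces. Let $\wt Z\to Z$ be an affinoid perfectoid torsor under a profinite group $G$. Then $\wt Z\times_ZZ'$ has an affinoid perfectoid $v$-cover $Z''$ with the following property. For each open subgroup $H\subseteq G$ and each power $M$ of $p$, some finite dimensional subspace of $\O^\flat(Z'')$ has distance $\le|t|^{M-1}$ from every $f\in\O^\flat(\wt Z)$ with
\[\|f\|<1\quad\text{and}\quad\|\gamma f-f\|<|t|^M\text{ for all }\gamma\in H.\]
\end{Lemma}
\begin{proof}
The preimage of $Z'$ in a resolution of $Z$ is covered by finitely many $U(\rho)$. Let $Z''$ be a cover of the disjoint union of the $\wt Z\times_ZU(\rho)$. Each $f$ defines a section of $\O^{\flat+}/t^M$ on $(\wt Z/H)\times_ZU$. By \eqref{eq:Scholze}, the restrictions of all the $t^{1/2}f$ lie in one finitely generated $\O_F$-module. After multiplication by $t^{1/2}$, its generators lift to $\O^{\flat+}(Z'')$.
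\end{proof}

\subsection{Sections have no zeros}
\begin{Proposition}\label{p:nozero}
A global section $s$ of an $\O^\flat$-bundle $W$ on $X$ that vanishes at one point $x$ is zero.
\end{Proposition}
\begin{proof}
By treating the components of a resolution one after another, we may assume that $X$ is smooth. By enlarging $K$, we may assume that $x\in X(K)$. Choose a chart $U$ containing $x$, and let $D(\rho)\subseteq U$ be the polydisc of small radius $\rho$ around $x$.

We first note a Schwarz lemma. Every section of $\O^+/p$ is constant near $x$. So by \eqref{eq:Scholze}, there is $\kappa<1$ such that any section on $D(\rho)$ that vanishes at $x$ is killed by $p^{1/2}$ on $D(\kappa\rho)$. By rescaling, $\kappa$ is independent of $\rho$. Hence for \emph{every} power $M$ of $p$, a section of $\O^{\flat+}/t^M$ on $D(\rho)$ that vanishes at $x$ is bounded by $|t|^{M/2}$ on $D(\kappa\rho)$.

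Fix a basis of $W_x$. Restriction to the fibre over $x$ maps $W(U_\infty)$ onto a dense subspace of the continuous maps $\Gamma\to W_x$. We can thus approximate our basis, viewed as a constant map, to precision better than $|t|^M$ by sections $e_M$. For $\rho$ below some $\rho_M$, these form a basis over the preimage of $D(\rho)$ which is $\Gamma$-invariant modulo $t^M$ and defines the same norm as $e_1$. Let $m(\rho)$ be the supremum of this norm of $s$ over $D(\rho)$. The Schwarz lemma, applied to the coordinates of a scalar multiple of $s$, gives
\[m(\kappa\rho)\le2|t|^{M/2}m(\rho)\quad\text{for }\rho\le\rho_M.\]

On the other hand, $\log m$ is convex in $\log\rho$. Indeed, if $f$ is a coordinate of $s$ in the basis $e_1$, then $f^\sharp$ is a uniform limit of functions on finite covers of $D(\rho_1)$. The supremum of such a function over $D(\rho)$ is $\max_j\|a_j\|_{D(\rho)}^{1/j}$, where the $a_j$ are the coefficients of its characteristic polynomial. So if $m$ had no zero, then $m(\kappa\rho)/m(\rho)$ would be bounded below as $\rho\to0$. This shows that $s$ vanishes on some $D(\rho)$.

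Finally, for a connected chart we have $\O(U_\infty)=\wh\bigoplus_\alpha T^\alpha\O(U)$, compatibly with restriction to rational subsets of $U$. Therefore a function on $U_\infty$ that vanishes over a non-empty open subset of $U$ is zero. Applying this to $\langle s,w\rangle^\sharp$ for $w\in W^\vee(U_\infty)$, and passing from chart to chart, we find $s=0$.
\end{proof}

Applied to exterior powers, this shows that morphisms of $\O^\flat$-bundles have constant rank. So $\O^\flat$-bundles form an abelian category of finite length with finite dimensional $\Hom$-spaces. We write $W^{\mathrm{ss}}$ for the semisimplification.

\begin{Lemma}\label{l:simple}
A simple $\O^\flat$-bundle $W$ stays simple over every complete algebraically closed extension $F'|F$.
\end{Lemma}
\begin{proof}
As $-\wh\otimes_FF'$ preserves kernels, $\Hom$ commutes with base change. We may assume that $F'$ maximises the length of $W_{F'}$. Then the simple factors of $W_{F'}$ stay simple over further extensions, so the socle of $W_{F'}$ is compatible with further base change. Its two pullbacks to $\Spa(F')\times_F\Spa(F')$ thus agree at all points, and it descends to a non-zero subbundle of $W$. Hence $W_{F'}$ is semisimple. It is simple because $\End(W_{F'})=\End(W)\otimes_FF'=F'$.
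\end{proof}

\section{Ultrapowers}

Fix a non-principal ultrafilter $\omega$ on $\N$. From now on, ``almost all'' and $o(1)$ refer to $\omega$. For a Banach space $R$, let $R^\omega$ be the space of bounded sequences modulo those that are $o(1)$. Then $F^\omega$ is a complete algebraically closed field. We write $X^\omega$ and $W^\omega$ for base changes to $F^\omega$. The results of \S3 apply to $X^\omega$.

By almost acyclicity, $\O^\omega:Z\mapsto\O^\flat(Z)^\omega$ is a $v$-sheaf on affinoid perfectoid spaces over $X$. It contains the $v$-sheaf
\[\O^{\an}:Z\mapsto\O^\flat(Z)\wh\otimes_FF^\omega=\O^\flat(Z\times_XX^\omega).\]
The inclusion is isometric, as one checks on finite dimensional subspaces of $\O^\flat(Z)$.

\begin{Definition}
An \textbf{$\omega$-bundle} is a finite locally projective $\O^\omega$-module on $X_v$. We call it \textbf{analytic} if it arises from an $\O^\flat$-bundle on $X^\omega$ by extension of scalars along $\O^{\an}\to\O^\omega$.
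\end{Definition}

A sequence $(u_k)$ in $\GL_r(\O^\flat(Y_1))$ with $\|u_k^{\pm1}\|$ bounded defines an $\omega$-bundle if it satisfies the cocycle condition up to $o(1)$. Two such are isomorphic if and only if $u_k'=u_k^{B_k}+o(1)$ with $\|B_k^{\pm1}\|$ bounded.

In the setting of Lemma~\ref{l:Montel}, call a bounded sequence $(f_k)$ in $\O^\flat(\wt Z)$ \emph{equicontinuous} if for each $\eta>0$ there is an open subgroup $H$ such that $\sup_{\gamma\in H}\|\gamma f_k-f_k\|<\eta$ for almost all $k$. By that lemma,
\begin{equation}\label{eq:equi}
\text{an equicontinuous sequence restricts over $Z'$ to a section of }\O^{\an}.
\end{equation}

\begin{Lemma}\label{l:ff}
The functor from $\O^\flat$-bundles on $X^\omega$ to $\omega$-bundles is fully faithful.
\end{Lemma}
\begin{proof}
Let $E$ be an $\O^\flat$-bundle on $X^\omega$ and let $s$ be a global section of its $\omega$-bundle. We must show that $s$ is a section of $E$. As $X$ is proper, it is covered by finitely many affinoids $Z'\Subset Z$. Choose torsors $\wt Z\to Z$ as above, and let $w$ be a section of $E^\vee$ over $\wt Z$. On $\wt Z\times H$ we have
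\[\pr_1^*\langle s,w\rangle-\pr_2^*\langle s,w\rangle=\langle\pr_1^*s,\pr_1^*w-\pr_2^*w\rangle,\]
and the norm of this tends to $0$ as $H$ shrinks. So $\langle s,w\rangle$ is equicontinuous, and \eqref{eq:equi} gives the claim.
\end{proof}

The next lemma controls the failure of $\Bun_r$ to be separated. Its proof uses the classical space of complete collineations, see \cite{Tha}.

\begin{Lemma}\label{l:ss}
Let $c_k,c_k'$ be cocycles of a $v$-vector bundle $V$, and let $n_k\to\infty$. If $(\varphi^{n_k}c_k^\flat)$ and $(\varphi^{n_k}c_k'^\flat)$ define analytic $\omega$-bundles $E$ and $E'$, then $E^{\mathrm{ss}}\cong E'^{\mathrm{ss}}$ on $X^\omega$.
\end{Lemma}
\begin{proof}
Write $c_k=(c_k')^{B_k}$. For $1\le a\le r$, multiply $\wedge^aB_k$ by a scalar so that its norm lies in $[e^{-1/p^{n_k}},1]$, tilt, and apply $\varphi^{n_k}$. By Lemma~\ref{l:ff}, we obtain non-zero morphisms $h_a:\wedge^aE\to\wedge^aE'$ on $X^\omega$. By Proposition~\ref{p:nozero}, they have constant rank.

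The $h_a$ satisfy all multihomogeneous equations over $\Z$ that hold among the exterior powers of a matrix. So at each point, the projective tuple $(h_a)_a$ is the reduction of $(\wedge^aB)_a$ for an invertible matrix $B$ over a valued field. Group the elementary divisors of $B$ by absolute value. After extending the field, this gives bases $e_i,e_i'$ of the fibres and integers $0=a_0<\dots<a_b=r$ such that for $a_{j-1}<a\le a_j$, up to a scalar,
\[h_a(e_I)=\begin{cases}e_I'&\text{if }\{1,\dots,a_{j-1}\}\subseteq I\subseteq\{1,\dots,a_j\},\\0&\text{otherwise.}\end{cases}\]
The $a_j$ are the indices for which $h_a$ has rank one, so they do not depend on the point. Thus $h_{a_j}$ defines a quotient $Q_j$ of $E$ and a subbundle $S_j\subseteq E'$, both of rank $a_j$, with $\det Q_j\cong\det S_j$. These form flags, and $h_{a_{j-1}+1}$ induces an isomorphism
\[\det Q_{j-1}\otimes\ker(Q_j\to Q_{j-1})\cong\det S_{j-1}\otimes S_j/S_{j-1}.\qedhere\]
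\end{proof}

Call an $\O^\flat$-line bundle $\ell$ \emph{power-bounded} if for every sequence of integers $N_k$, the bundles $\ell^{N_k}$ have cocycles that define an analytic $\omega$-bundle.

\begin{Lemma}\label{l:lines}
Pro-finite-\'etale $\O^\flat$-line bundles are power-bounded. If $X$ is smooth and projective, then every $\O^\flat$-line bundle $\ell$ is power-bounded.
\end{Lemma}
\begin{proof}
The first part holds because $N_k$ converges in $\wh\Z$ along $\omega$, so that the $N_k$-th powers of a continuous character converge uniformly.

For the second part, the $v$-line bundles on $X$ rigidified at the base point are parametrised by a rigid group $P$, which is an extension of $H^0(X,\Omega^1(-1))\otimes\mathbb G_a$ by $\uP_X$ \cite[Theorem~3.5]{H1}. Since $\O^{\flat\times}=\varprojlim_{x\mapsto x^p}\O^\times$, the rigidified $\O^\flat$-line bundles are parametrised by $\wt P=\varprojlim_{[p]}P$. The map $[p]$ is finite \'etale, so $\wt P\to P$ is quasi-compact.

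The image of $\ell$ in $P$ is infinitely $p$-divisible, so its N\'eron--Severi class is torsion. The multiples of its image in $H^0(X,\Omega^1(-1))$ are bounded, and $\uP_X^\tau$ is proper. Hence all powers of $\ell$ lie in a quasi-compact open subset of $\wt P$. Choose an affinoid perfectoid quasi-pro-\'etale cover $T$ of this subset, and lift $\ell^{N_k}$ to $z_k\in T(F)$. The sequence $(z_k)$ is a point of $T(F^\omega)$. The fibre of the universal bundle at this point is a line bundle on $X^\omega$, and a basis of its $\omega$-bundle on $Y$ is given by a sequence of bases of the $\ell^{N_k}$.
\end{proof}

\section{A compactness theorem}

Let $V$ be a $v$-vector bundle of rank $r$ on $X$. The goal of this section is the following.

\begin{Theorem}\label{t:compact}
Let $n_1<n_2<\cdots$, and let $c_k$ be cocycles of $V$ such that $\varphi^{n_k}c_k^\flat$ converges. If $n_k'\le n_k$ and $n_k'\to\infty$, then the $\omega$-bundle $(\varphi^{n_k'}c_k^\flat)$ is analytic.
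\end{Theorem}

\subsection{Uniform decompletion}
Let $U$ be a chart of a smooth rigid space over $X$. We first recall the usual decompletion.

\begin{Lemma}\label{l:Sen}
For some $n_0$, there is a $\Gamma$-stable finite projective $\O(U_{n_0})$-submodule $D\subseteq V(U_\infty)$ with $D\otimes_{\O(U_{n_0})}\O(U_\infty)=V(U_\infty)$.
\end{Lemma}
\begin{proof}
The $\O(\TT_\infty)$-module $V(U_\infty)$ is finite projective. Choose a complement that is defined over some $\O(\TT_n)$. We obtain a free module with a continuous semilinear action of $p^n\Gamma$, and the action is small on $p^{n_0}\Gamma$ for $n_0\gg0$. By Faltings' local correspondence on the torus $\TT_{n_0}$ (\cite{Fal}, \cite[Theorem~6.5]{H3}), there is a basis on which $p^{n_0}\Gamma$ acts by matrices over $\O(\TT_{n_0})$ of distance $<|\zeta_p-1|$ from $1$.

Expanding in the monomials $T^\alpha$, we see that the $\O(\TT_{n_0})$-span of this basis consists of those $s$ with $\limsup_j\|(\gamma-1)^js\|^{1/j}<|\zeta_p-1|$ for all $\gamma\in p^{n_0}\Gamma$. It therefore respects the direct sum, and its part $D$ in $V(U_\infty)$ is stable under $\Gamma$ and $\O(U_{n_0})$. It is projective over $\O(U_{n_0})$ because $U\to\TT$ is finite \'etale.
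\end{proof}

For $n\ge n_0$, let $D_n=D\otimes\O(U_n)$. Then $V(U_\infty)=\wh\bigoplus_\alpha T^\alpha D_n$, where $\alpha$ runs through $\Z[\frac1p]^d\cap[0,p^{-n})^d$. Let $P_n$ be the projection to $D_n$. Let $\cH_n$ be the completed residue field of the Gauss point of $\TT_n$, for $n\le\infty$. The point of the next result is that the constants do not depend on the norm.

\begin{Proposition}\label{p:uniform}
There are $C$ and $n_1$ such that for every $\Gamma$-invariant norm on the $\cH_\infty$-vector space $V(U_\infty)\otimes_{\O(\TT_\infty)}\cH_\infty$ and all $n\ge a\ge n_1$, we have:
\begin{enumerate}
\item $\|P_n\|\le e^{C/p^n}$.
\item $\|\gamma s-s\|\le e^{-p^{a-n}/2}\|s\|$ for all $s\in D_n$ and $\gamma\in p^a\Gamma$.
\end{enumerate}
\end{Proposition}

For the proof, let a group $G$ act isometrically on a non-archimedean field $E$, preserving a closed subfield $E_0$. Let $M$ be a normed $E$-vector space with an isometric semilinear $G$-action and a $G$-stable $E_0$-form $M_0$. We say that $(M,M_0)$ has property $(\mathrm T_c)$ if
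\[\dist(w,M_0)\le e^c\sup_{g\in G}\dist(gw-w,M_0)\quad\text{for all }w\in M.\]

\begin{Lemma}\label{l:GS}
Assume that $(E,E_0)$ has $(\mathrm T_c)$ with $c>0$. Assume that $G$ acts on a basis $e_1,\dots,e_m$ of $M_0$ by upper triangular matrices whose diagonal entries are within $e^{-4^mc}$ of $1$. Then $(M,M_0)$ has $(\mathrm T_{4^mc})$, and $M_0$ has a basis that is orthogonal in $M$ up to the factor $e^{4^mc}$.
\end{Lemma}
\begin{proof}
Let $\chi(g)$ be the last diagonal entry. If $b<4^mc$, then the ultrametric inequality allows us to replace $gw-w$ by $gw-\chi(g)^{\pm1}w$ in $(\mathrm T_b)$. This settles the case $m=1$.

Let $M'$ be the span of $e_1,\dots,e_{m-1}$. By induction, the lemma holds for $M'$ with constant $b=4^{m-1}c$. Let $\bar e_m$ be the image of $e_m$ in $M/M'$, and choose $w=e_m+w'$ with $w'\in M'$ and $\|w\|\le e^{c/2}\|\bar e_m\|$. The vector $gw-\chi(g)w\in M'$ has norm $\le\|w\|$ and is congruent to $gw'-\chi(g)w'$ modulo $M_0'$. Hence $\dist(w',M_0')\le e^b\|w\|$. So $\bar e_m$ has a lift $e'\in M_0$ with $\|e'\|\le e^{b+c}\|\bar e_m\|$. The projection $\pi:M\to M'$ along $e'$ has norm $\le e^{b+c}$ and maps $M_0$ to $M_0'$. This gives a basis that is orthogonal up to $e^{2b+c}$.

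Now let $w\in M$ be arbitrary, and put $\delta=\sup_g\dist(gw-w,M_0)$. By $(\mathrm T_c)$ for $M/M'$, we can write $w=w_0+u+w'$ with $w_0\in M_0$, $\|u\|\le e^{2c}\delta$ and $w'\in M'$. Applying $\pi$ shows that $\dist(gw'-w',M_0')\le e^{b+3c}\delta$. Thus $\dist(w,M_0)\le e^{2b+3c}\delta$, and $2b+3c\le4^mc$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
The abelian group $G=p^{n_0}\Gamma$ acts linearly on $D\otimes\cH_{n_0}$, so it is triangular over a finite extension $E|\cH_{n_0}$. After increasing $n_0$, the diagonal entries are within $e^{-1}$ of $1$, and $E_n=E\otimes_{\cH_{n_0}}\cH_n$ is a field for all $n_0\le n\le\infty$.

The decomposition $\cH_\infty=\wh\bigoplus T^\alpha\cH_n$ is orthogonal. For $\alpha\ne0$, some element of $G$ multiplies $T^\alpha$ by a root of unity $\zeta$ with $|\zeta-1|\ge e^{-p^{n_0-n}}$, and the same holds for each monomial in $T^\alpha\cH_n$. So $(\cH_\infty,\cH_n)$ has $(\mathrm T_c)$ with $c=p^{n_0-n}$.

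We apply Lemma~\ref{l:GS} twice. Applied to $(M,M_0)=(E_\infty,E_n)$, it shows that this pair has $(\mathrm T_c)$ with $c=O(p^{-n})$, and that the projection $E_\infty\to E_n$ has norm $e^{O(p^{-n})}$. Next we apply it over $E_\infty$ to $M_0=D\otimes E_n$, with the scalar extension of the given norm. For large $n$, this gives a basis of $D\otimes E_n$ that is orthogonal up to $e^{O(p^{-n})}$. Part 1 follows. After increasing $n_0$, it holds for all $n\ge n_0$.

For part 2, let $e^{-b_n}$ be the norm of $\gamma-1$ on $D_n$. Write $\gamma=\gamma_0^{p^{a-n_0}}$ with $\gamma_0\in G$. On $D\otimes\cH_{n_0}$, which has dimension $m$ say, $\gamma_0$ is an isometry with eigenvalues within $e^{-1}$ of $1$. By Cayley--Hamilton, $\|(\gamma_0-1)^m\|\le e^{-1}$ there. So the norm of $\gamma-1$ on $D$ tends to $0$ as $a\to\infty$, uniformly in the norm. As $\gamma$ is $\O(\TT_a)$-linear, part 1 for $P_{n_0}$ gives $b_a\ge1/2$ for large $a$.

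Expanding elements of $D_{n+1}$ in terms of $D_n$, part 1 also gives
\[b_{n+1}\ge\min(b_n,p^{a-n-1})-C/p^n.\]
If $p^a\ge2pC$, then $b_n\ge p^{a-n}/2$ follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:compact}}
Choose finitely many charts $U_i$ of a resolution of $X$ such that the $U_i(\rho)$ cover it. Put $Z_i=U_{i,\infty}$, and let $Z_i'$ be the preimage of $U_i(\rho)$. Then $Z_i\times_XZ_j$ is Zariski closed in $Z_i\times Z_j$, hence affinoid perfectoid. It is a torsor over the affinoid $U_i\times_XU_j$.

By Lemma~\ref{l:cocycle}, the $c_k$ define a family over $\N\cup\{\infty\}$. Its restriction to $(\N\cup\{\infty\})\times Z_i$ is a finite projective module. Choosing a dual pair of generating systems, passing to the fibre at $k$ and undoing $\varphi^{n_k}$, we obtain a finite sum
\[\mathrm{id}=\sum_bs_b\otimes s_b',\qquad s_b\in V(Z_i),\quad s_b'\in V^\vee(Z_i).\]
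We omit the indices $i$ and $k$. Since everything comes from one family, the pairings of these sections on $Z_i\times_XZ_j$ have norm $\le e^{O(p^{-n_k})}$. So do their coordinates on $Y\times_XZ_i$ in the basis that defines $c_k$.

Put $\|s\|=\sup_{b,\gamma}\|\langle s,\gamma s_b'\rangle\|$ for $s\in V(Z_i)$, and define a norm on $V^\vee(Z_i)$ in the same way. These are norms as in Proposition~\ref{p:uniform}, because the supremum norm on $\O(Z_i)$ is induced by the spectral norm of $\O(Z_i)\otimes\cH_\infty$. As $s=\sum_b\langle s,s_b'\rangle s_b$, and similarly for the dual, we have
\begin{equation}\label{eq:pair}
\|\langle s,s'\rangle\|\le e^{O(p^{-n_k})}\|s\|\,\|s'\|\quad\text{on }Z_i\times_XZ_j.
\end{equation}

Now let $n=n_k'$, and use the dual of $D$ to decomplete $V^\vee$. Expand $s_b=\sum_\alpha T^\alpha s_{b,\alpha}$ with $s_{b,\alpha}\in D_n$. The identity lies in $D\otimes D^\vee$, so applying $P_n$ gives a convergent sum
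\[\mathrm{id}=\sum_{b,\alpha}s_{b,\alpha}\otimes P_n(T^\alpha s_b')=:\sum_\mu\sigma_\mu\otimes\sigma_\mu'.\]
By Proposition~\ref{p:uniform}(1), the $\sigma_\mu$ and $\sigma_\mu'$ have norm $\le e^{O(p^{-n})}$. By \eqref{eq:pair} and Proposition~\ref{p:uniform}(2), the functions
\[f_{\mu\nu}=\varphi^n\langle\sigma_\mu,\sigma_\nu'\rangle^\flat\in\O^\flat(Z_i\times_XZ_j)\]
are bounded, and $p^a\Gamma\times p^a\Gamma$ moves them by $O(e^{-p^a/2})+o(1)$. These bounds are uniform in $k,\mu,\nu$.

Next, we reduce to a bounded number of indices. On the diagonal $Z_i$, the principal $r\times r$ minors of $(\langle\sigma_\mu,\sigma_\nu'\rangle)$ add up to the trace of $\wedge^r\mathrm{id}$, which is $1$. So finitely many principal minors of $(f_{\mu\nu})$ add up to $1+o(1)$. By Lemma~\ref{l:Montel}, on a cover of $Z_i'$ and for almost all $k$, all these minors are within $1/2$ of a fixed space of finite dimension $N$. A finitely generated $\O_F$-submodule of this space is generated by $N$ of its given generators. Hence an $\O_F$-linear combination of $N$ minors is within $1/2$ of $1$ on $Z_i'$. We keep only the $rN$ indices that occur in them.

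Let $\mathcal U$ be the $\omega$-bundle in the theorem. Tilting coordinates, applying $\varphi^{n_k'}$ and letting $k$ vary, we obtain finitely many sections $\sigma_\mu$ of $\mathcal U$ and $\sigma_\mu'$ of $\mathcal U^\vee$ on each $Z_i'$. By \eqref{eq:equi}, their pairings on $Z_i'\times_XZ_j'$ lie in $\O^{\an}$. Their principal minors generate the unit ideal of $\O^{\an}(Z_i')$.

After inverting one of these minors, the corresponding $r$ sections form a basis of $\mathcal U$. By Cramer's rule, all other $\sigma_\mu$, from any chart, then have coordinates in the localisation of $\O^{\an}$. So the $\O^{\an}$-span of the $\sigma_\mu$ is projective of rank $r$, generates $\mathcal U$, and is preserved by the descent datum. It descends to an $\O^\flat$-bundle on $X^\omega$ whose $\omega$-bundle is $\mathcal U$.\qed

\section{From limit points to representations}

\subsection{Periodicity of the graded pieces}
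\begin{Proposition}\label{p:key}
Let $W$ be a semisimple limit point of $V$. Assume that the determinant of every subbundle of $W$ is power-bounded. Then $V$ is pro-finite-\'etale.
\end{Proposition}
\begin{proof}
Choose cocycles with $\varphi^{n_k}c_k^\flat\to g$ as in Lemma~\ref{l:cocycle}. Put $m_k=n_{k+1}-n_k$ and
\[u_k=\varphi^{n_k}c_{k+1}^\flat,\quad\text{so that}\quad\varphi^{m_k}u_k\to g.\]
The $\omega$-bundle $(u_k)$ is analytic by Theorem~\ref{t:compact}. By Lemmas~\ref{l:ss} and \ref{l:simple}, it has a filtration whose graded pieces are the base changes of the simple factors of $W$.

As $Y$ is totally disconnected, Gaussian elimination on clopen partitions puts this filtration into standard position by matrices $Q_k$ with $\|Q_k^{\pm1}\|\le1$. We replace $u_k$ by $u_k^{Q_k}$. Now $u_k$ is block upper triangular up to $o(1)$, and its block diagonal part $d_k$ satisfies $(d_k)\cong W^\omega$. Since $\|\varphi^{m_k}Q_k^{\pm1}\|\le1$, we still have $(\varphi^{m_k}u_k)\cong W^\omega$.

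\smallskip\noindent\emph{Step 1: We have $(\varphi^{m_k}d_k)\cong W^\omega$.}
The matrices $\varphi^{m_k}u_k$ are again block triangular up to $o(1)$. This gives a filtration of $W^\omega$ by $\omega$-subbundles. As $W^\omega$ is semisimple, it suffices to show that they come from subbundles on $X^\omega$.

Consider the step spanned by the first $a$ basis vectors, and let $\delta_k$ be the determinant of the corresponding part of $d_k$. Then $(\delta_k)\cong\ell^\omega$, where $\ell$ is the determinant of a subbundle of $W$. So $\delta_k$ is $1+o(1)$ times a cocycle of $\ell$. Hence $\varphi^{m_k}\delta_k$ is $1+o(1)$ times a cocycle of $\ell^{p^{m_k}}$. By assumption, these powers have cocycles $\lambda_k$ such that $(\lambda_k)$ is analytic. We thus find units $y_k$ on $Y$ with
\[(\varphi^{m_k}\delta_k)^{y_k}=(1+o(1))\lambda_k.\]
Scale them so that $\frac12\le\|y_k\|\le1$. Then $y_k\,e_1\wedge\dots\wedge e_a$ defines a non-zero morphism $(\lambda_k)\to\wedge^aW^\omega$. It is defined on $X^\omega$ by Lemma~\ref{l:ff}, and it has no zeros by Proposition~\ref{p:nozero}. It is therefore the Pl\"ucker vector of a subbundle on $X^\omega$ that induces the given step.

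\smallskip\noindent\emph{Step 2: Lang's theorem.}
By Step 1, there are a constant $C\ge0$ and matrices $A_k$ with $\|A_k^{\pm1}\|\le e^C$ and
\[\varphi^{m_k}d_k=d_k^{A_k}+o(1).\]
Let $q_k=p^{m_k}$. The invertible solutions of $B_k=A_k\varphi^{m_k}(B_k)$ form a finite \'etale cover of the tilt of $Y$, so there is a solution. From $\|B_k^{\pm1}\|^{q_k}\le e^C\|B_k^{\pm1}\|$ we get $\|B_k^{\pm1}\|\le e^C$ and $\|\varphi^{m_k}B_k^{\pm1}\|\le e^{2C}$. Thus $h_k=d_k^{B_k}$ satisfies $\varphi^{m_k}h_k=h_k+o(1)$. Entry by entry, this shows that $h_k=\bar h_k+o(1)$ for a locally constant matrix $\bar h_k$ over $\F_{q_k}$. For almost all $k$, this matrix is an invertible cocycle.

Conjugate $u_k$ by a block scalar matrix, independent of $k$, that makes the blocks above the diagonal smaller than $e^{-2C}/2$. This does not change $d_k$, and the blocks below the diagonal stay $o(1)$. Then $\|u_k^{B_k}-\bar h_k\|\le1/2$ for almost all $k$. Apply $\varphi^{-n_k}$ and untilt the changes of basis. For large such $k$, we obtain a cocycle of $V$ to which Lemma~\ref{l:near1} applies.
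\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:easy}, it remains to deduce (a) from (b), and from (d) when $X$ is smooth and projective. In both cases $V$ has a limit point $W$, say $\varphi^{n_k}c_k^\flat\to g$. A cocycle of $W^{\mathrm{ss}}$ is a limit of cocycles of $W$, obtained by conjugating with block scalar matrices. By a diagonal argument, we may therefore assume that $W$ is semisimple and that $g$ is block diagonal with simple blocks. In the projective case, Lemma~\ref{l:lines} and Proposition~\ref{p:key} finish the proof.

Now assume (b). Let $\ell$ be the determinant of one of the blocks. By the same two results, it suffices to show that $\ell$ is pro-finite-\'etale. For this we run Frobenius backwards. Choose $k(j)$ growing so fast that $n_j'=n_{k(j)}-j$ is strictly increasing and
\[\varphi^{n_j'}c_{k(j)}^\flat-\varphi^{-j}g\to0.\]
By (b), after passing to a subsequence of the $j$, the sequence $\varphi^{n_j'}V$ converges to some $W'$. By Theorem~\ref{t:compact}, the $\omega$-bundle $(\varphi^{-j}g)_j$ is analytic. Its blocks are analytic too, by Lemma~\ref{l:ff} applied to the idempotents. By Lemmas~\ref{l:ss} and \ref{l:simple}, their simple factors are base changes of simple factors of $W'$.

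The determinant of our block is thus isomorphic to $\ell'^\omega$ for an $\O^\flat$-line bundle $\ell'$ on $X$. This means that $\varphi^{-j}\ell\otimes\ell'^{-1}$ has a cocycle $1+o(1)$. By Lemma~\ref{l:near1}, it is pro-finite-\'etale for almost all $j$. Taking the quotient for two values $j<j'$ and applying $\varphi^{j'}$, we see that $\ell^N$ is trivial on $\wt X$ for $N=p^{j'-j}-1$. Since $\mu_N$-torsors on $\wt X$ are trivial, so is $\ell$.
\end{proof}

\subsection{Families}
\begin{proof}[Proof of Theorem~\ref{t:family}]
For affinoid perfectoid $T$, we have $\O(\wt X\times T)=\O(T)$, and $H^1(\wt X\times T,\O^+/p)$ is almost zero \cite[Proposition~3.9]{H1}. So $\MB$ is the full substack of bundles that are, locally on $T$, trivial on $\wt X\times T$. Moreover, Lemma~\ref{l:near1} holds over $T$ with the same proof. We may assume that $T$ is strictly totally disconnected. Then a strict norm inequality over a point $z:\Spa(K')\to T$ spreads to a clopen neighbourhood of $z$.

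Suppose that $V$ comes from a representation $\rho$. After conjugation, we have $\|\rho-[\bar\rho]\|<1$ at $z$ with $\bar\rho$ defined over a finite field, and hence the same near $z$. The proof of Proposition~\ref{p:easy} now gives the extension to $\wh\N$.

Conversely, suppose that the extension exists. Then $V_z$ is topologically torsion, as $\wh\N$ is sequentially compact. So $V_z$ is pro-finite-\'etale on $X_{K'}$ by Theorem~\ref{t:main}.

Every finite \'etale cover of $X_{K'}$ comes from $X$, by the usual argument. It spreads out to $X\times S$ for a connected smooth affinoid $S$ over $K$. Its isomorphisms with the fibre at a $K$-point of $S$ form a finite \'etale cover of $X\times S$. The Stein factorisation of this cover over $S$ is finite \'etale, so all geometric fibres are isomorphic.

Thus $V_z$ has a basis on $Y\times z$ whose cocycle is $1$ over $Y\times_{\wt X}Y$. Approximate it by sections on $Y\times T$. Near $z$, these form a basis that satisfies the hypothesis of Lemma~\ref{l:near1}.
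\end{proof}

\section{The Higgs side depends on choices}

Let $X$ be a curve as in Theorem~\ref{t:noDol}. By \cite{H1}, a line bundle is pro-finite-\'etale if and only if it is topologically torsion in $\uP_X(K)$, and such line bundles form an open subgroup. By Lemma~\ref{l:near1}, small perturbations of a cocycle of a pro-finite-\'etale bundle are pro-finite-\'etale. We need a statement in the other direction.

\begin{Lemma}\label{l:robust}
Let $L_1,L_2$ be line bundles of degree $0$ that are not topologically torsion. If $V$ has a cocycle sufficiently close to a fixed cocycle of $L_1\oplus L_2$, then $H^0(\wt X,V)=0$.
\end{Lemma}
\begin{proof}
We use two facts from potential theory on proper Berkovich curves \cite{Thu}. Subharmonic functions on a connected such curve are constant. A line bundle of degree $0$ has a continuous metric for which $\log|s|$ is subharmonic for every local section $s$. We endow $L_1,L_2$ with such metrics.

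A non-zero section of $V$ on $\wt X$ gives sections $s_i$ of $L_i$ on $Y$, say with $m:=\sup|s_1|\ge\sup|s_2|$. If the cocycles are close enough, the two pullbacks of $s_1$ to $Y\times_{\wt X}Y$ differ by at most $m/4$. So $u=\max(|s_1|,m/2)$ is a continuous function on $\wt X$.

Let $X'\to X$ be a connected finite \'etale cover, and let $u'$ be the maximum of $u$ along the fibres of $\wt X\to X'$. Each point of $X'$ has an affinoid neighbourhood on which $L_1$ has a generator of nearly constant norm. Choose an affinoid perfectoid pro-finite-\'etale cover of it that factors through $\wt X$. By almost acyclicity, $s_1$ is within $m/3$ of a section on this cover, which we can take to come from a finite level. If $a_j$ are the coefficients of its characteristic polynomial, then locally
\[u'=\max\big(m/2,\ \max_j|a_j|^{1/j}\big).\]
So $\log u'$ is subharmonic, and $u'=m$. As $X'$ is arbitrary, $|s_1|=m$ everywhere. Thus $s_1$ is a basis of $L_1$ to which Lemma~\ref{l:near1} applies, a contradiction.
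\end{proof}

We recall the shape of the correspondence from \cite{H2} and \cite[\S2]{XZ}, omitting Tate twists. A Higgs bundle $(E,\theta)$ is a module over its spectral algebra $\mathcal B$, and its $v$-vector bundle is $S_{\mathbb X}(E,\theta)=E\otimes_{\mathcal B}\mathcal K$. Here $\mathcal K$ is the exponential of the image under $T_X\to\mathcal B$ of a class in $H^1_v(X,T_X)$ determined by $\mathbb X$. We use two properties.
\begin{enumerate}[(i)]
\item Replacing $\theta$ by $\lambda\theta$ multiplies this image by $\lambda$. For small $\lambda$, the module $\mathcal K$ is given by the usual exponential of a cocycle. Hence $S_{\mathbb X}(E,\lambda\theta)$ has cocycles that converge to a cocycle of $E$ as $\lambda\to0$.
\item If $\theta$ is nilpotent and $E$ has rank two, then $\mathcal B=\O\oplus T_X$. Changing the lift by a class in $H^1(X,T_X)$ twists the correspondence by the associated invertible $\mathcal B$-module, up to sign \cite[\S\S2.1--2.2]{XZ}.
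\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t:noDol}]
Differences of points generate $\uP^0_X(K)$, so some $\O(x_1-x_2)$ is not topologically torsion. Choose two further points $x_3$ and $x_4$, so close to $x_1$ and $x_2$ that $\O(x_1-x_3)$ and $\O(x_2-x_4)$ are topologically torsion. As the genus is at least $5$, some non-zero $\eta\in H^0(X,\Omega^1)$ vanishes at all four points.

Let $G=\O(x_1+x_2)\otimes_KK^2$. For a tuple $l=(l_1,\dots,l_4)$ of lines in $K^2$, let $E_l\subseteq G$ be the sheaf of sections whose value at each $x_i$ lies in $l_i$. With $a=[1:1]$ and $b=[1:\zeta_p]$, we get
\begin{align*}
E&:=E_{(a,a,b,b)}\cong\O(x_1+x_2-x_3-x_4)\oplus\O,\\
E'&:=E_{(a,b,a,b)}\cong\O(x_1-x_4)\oplus\O(x_2-x_3).
\end{align*}
Both summands of $E$ are topologically torsion, and neither summand of $E'$ is.

For any $h\in M_2(K)$, the Higgs field $\theta=h\eta$ on $G$ preserves every $E_l$. By (i) and Lemmas~\ref{l:near1} and \ref{l:robust}, for small $\lambda\ne0$, the bundle $S_{\mathbb X}(E,\lambda\theta)$ comes from a representation and $S_{\mathbb X}(E',\lambda\theta)$ does not.

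Let $h\ne0$ have trace zero. Then the spectral algebra $\mathcal B$ of $\lambda\theta$ is a subalgebra of $\O[h]$, with equality away from the zeros of $\eta$. Suppose that $u\in K[h]^\times$ maps $a$ to $b$. Let $\tau\subseteq\O[h]$ be the invertible $\mathcal B$-module that equals $u\mathcal B$ near $x_2$, equals $u^{-1}\mathcal B$ near $x_3$, and equals $\mathcal B$ elsewhere. Then
\[(E,\lambda\theta)\otimes_{\mathcal B}\tau\cong(E',\lambda\theta).\]

For part 1, take $h=\mathrm{diag}(1,-1)$ and $u=\mathrm{diag}(1,\zeta_p)$. Then $\tau^{\otimes p}\cong\mathcal B$.

For part 2, take $h=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $u=1+(\zeta_p-1)h$. Then $\tau$ is trivial modulo the nilradical, so it comes from $H^1(X,T_X)$. By (ii), there is a lift $\mathbb X'$ with $S_{\mathbb X'}(E,\lambda\theta)\cong S_{\mathbb X}(E',\lambda\theta)$.
\end{proof}

In the isomorphism of \cite[Theorem~1.1]{HX}, two points of the twisting torsor over the same point of the Hitchin base differ by a $p$-power torsion line bundle on the spectral curve. If this isomorphism identified $\MB$ with the twist of a substack $\MD$ of Higgs bundles, then $\MB(K)$ would be stable under these line bundles. Part 1 rules this out.

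\end{document}
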